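# More Machines, No Faster: A Feasibility Test for Sporadic Tasks

Claude

*Autonomous unpublished manuscript*

> **Sporadic task** — a source of jobs whose size, relative deadline and minimum spacing are known in advance, but whose arrival times are not.

**Abstract.** Can we determine efficiently, up to a constant factor, how many machines a system of sporadic tasks needs, if faster machines are not available? Im, Moseley, Pruhs and Stein (2017) left this question open even with a factor of O(log log m). We answer it in the affirmative. Given a task system and m machines, our polynomial-time test reaches one of two conclusions. Either some legal arrival pattern cannot be scheduled on these machines even with full knowledge of the future, or an explicit online scheduler meets every deadline of every legal pattern on O(m) machines of the same speed. The test rests on a structural theorem: after rounding to powers of two, one periodic arrival pattern is worst up to a constant factor. This pattern has exponentially many jobs, but its load can be computed quickly by pouring them into nested vessels. We then extend both the test and the scheduler to machines of arbitrary different speeds, where a constant number of copies of each machine suffices.

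## 1. Introduction

### 1.1. Setting

#### 1.1.1. Meeting Deadlines

Consider a controller that receives jobs over time. Each job has a size and a deadline. It may be interrupted and moved between machines, but it cannot run on two machines at once.

A scheduler that does not know the future needs extra resources. Faster machines give every job time to spare. Additional machines do not: a job that must run during almost all of its window must still do so. We study this second, weaker kind of help.

Our starting point is the hydraulic construction of Gonczarowski and Tennenholtz [10]. They compute equilibrium loads for customers with nested sets of acceptable providers by pouring liquid, most restricted customers first, into vessels joined by one-way valves. In Section 3 we pour the waiting time of each job into such a row of vessels. This gives the scheduler on which our test relies.

**Theorem 1.1 (Informal version of Theorem 3.1).** *Jobs that fit on m identical machines can be scheduled online on O(m) such machines.*

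#### 1.1.2. A Feasibility Test

In a real-time system the jobs come from recurring tasks, and the hardware must be chosen before any job arrives. An online guarantee alone does not say how much hardware to buy, since that depends on the worst of infinitely many arrival patterns.

Im et al. [15, Section 1.1] therefore asked for an efficient test that either shows a task system to be infeasible on m machines, or shows that their algorithm schedules it on O(m log log m) machines. Our first main result provides such a test, with a constant factor.

**Theorem 1.2 (Informal version of Theorems 4.3–4.5 and Corollary 4.6).**
1. *For tasks with little time to spare, a rounded periodic arrival pattern is worst up to a constant factor.*
2. *The number of machines that this pattern needs can be computed exactly in polynomial time.*
3. *The number of machines that any task system needs can be approximated within a constant factor in polynomial time, and an online scheduler attains the computed number.*

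The best possible factor is at least 2 unless P = NP, since deciding whether one machine suffices is coNP-hard [8].

#### 1.1.3. Machines of Different Speeds

Suppose now that the machines have different speeds, and that we may only duplicate them. We can no longer round speeds down, because an arbitrarily small loss may make a job impossible. Moreover, an offline schedule can let a job get ahead on a fast machine so that it can pause at a future moment of congestion. Our second main result is that a constant number of copies is nevertheless enough.

**Theorem 1.3 (Informal version of Theorems 5.5 and 5.6).** *There is an absolute constant C such that, for machines of any speeds:*
1. *Jobs that fit on the machines can be scheduled online on C copies of each machine.*
2. *A polynomial-time test either shows that a given task system is infeasible on the machines, or shows that it can be scheduled online on C copies of each.*

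### 1.2. Alternative Interpretations/Applications

The model applies whenever a client can use only one server at a time. For example, the machines may be charging points of various powers, and the tasks may be vehicles that return to a depot at unpredictable times. Theorem 1.3 then estimates how many charging points of the existing types guarantee that every vehicle leaves fully charged.

### 1.3. Related Work

Bonifaci, Marchetti-Spaccamela and Stiller [5] give a polynomial-time test for sporadic tasks with machines of speed roughly 2. Their test considers the work forced into a single time interval. Example 4.1 shows that this quantity can underestimate the number of machines by an unbounded factor. Exact tests exist, but take at least exponential time [4]. When each task must stay on one machine, Chen et al. [6] give approximation factors that depend on the task parameters.

Online scheduling with extra machines was studied by Phillips et al. [18]. Chen, Megow and Schewior [7] obtained the factor O(log m). It was improved to O(log m / log log m) in [2], and to O(log log m) in [15], the best published bound that we know of. Our scheduler takes from [7] the order in which jobs are scanned and the division of a job's spare time into equal budgets. There, the budgets are isolated from each other. Here, they are joined by one-way valves.

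For machines of different speeds, Funk, Goossens and Baruah [9] give sufficient conditions for earliest-deadline-first scheduling, and Anand et al. [1] treat maximum weighted flow time with extra speed. We know of no earlier constant bound on the number of copies without extra speed.

We use the construction of [10], rather than its theorems, in three places: the scheduler, the evaluation of the periodic pattern, and Lemma A.1. That lemma is a form of Riesz's rising sun lemma [19], and similar enlargements of sets of times are used in [7]. The proof of Theorem 4.3 uses down-compression from extremal set theory [16]. The theorem itself is an approximate multiprocessor analogue of the critical instant of Liu and Layland [17]. The pouring step of Algorithm 2 is the Gale–Ryser greedy step [20], and we analyse it with the alternating-path criterion used for semi-matchings [12].

## 2. Notation

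**Definition 2.1 (Notation).**

- *(Jobs).* A job j has a window I_j = [r_j, d_j) with nonnegative integer endpoints, and a size p_j > 0. Job sets are finite. An online scheduler learns of j at its release time r_j.
- *(Platforms).* A platform is a list of machine speeds s_1 ≥ … ≥ s_m > 0. A job set is *feasible* on it if each job can receive p_j units of work within its window. Preemption and migration are allowed at any real time. No job uses two machines at once, and no machine serves two jobs at once.
- *(Tasks).* A task system 𝒯 consists of n tasks. Task i has a size p_i, a relative deadline D_i and a period Π_i, where D_i ≤ Π_i are positive integers. (For D_i > Π_i, see Remark 5.7.) In a *legal* job set, the jobs of task i have size p_i and windows of length D_i, and are released at least Π_i apart.
- *(Time Sets).* A time set T is a nonempty finite union of intervals [a, b) with a < b. Its length is |T|.
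- *(Numbers).* Input numbers are rational and given in binary. We write x⁺ = max{x, 0}.

In Sections 3 and 4, all machines have speed 1 and p_j ≤ |I_j| for every job.

**Definition 2.2 (Laxity; Load).** The *laxity* of job j is ℓ_j = |I_j| − p_j. The job is *loose* if p_j ≤ |I_j|/2, and *tight* otherwise. The same terms apply to tasks. The *load* of a job set J is

$$L(J)=\sup_T \frac1{|T|}\sum_{j\in J}\bigl(|T\cap I_j|-\ell_j\bigr)^+ .$$

We write L*(𝒯) for the supremum of L(J) over all legal job sets J.

The summand is work that j must receive during T. Hence, if J is feasible on m machines, then L(J) ≤ m. The converse also holds [7, 13], although our proofs do not need it. Note that L(J ∪ J′) ≤ L(J) + L(J′).

## 3. Prelude: The Scheduler

In this section we describe the scheduler that our test certifies. Proofs are given in Appendices A.1 and A.2.

The scheduler is given a positive integer κ that bounds the load. Let K = 3800κ. Order the jobs by release time, breaking ties in a fixed way. The words "earlier" and "later" refer to this order.

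Each tight job j owns vessels 0, …, K−1, each of capacity ℓ_j/K. While j waits and c later tight jobs are running, liquid enters vessel c at unit rate. Valves allow flow only toward smaller indices, and the liquid settles in the nonfull vessel of smallest index. The job runs when vessels 0, …, c are all full.

**Algorithm 1 (One-Way Vessels).** At each time t:

1. On 6κ machines, run the unfinished loose jobs whose windows contain t, giving priority to shorter windows.
2. Set c = 0. Scan the tight jobs whose windows contain t from latest to earliest, stopping if c = K. If job j has so far waited at least (c+1)ℓ_j/K, select it and increase c by one.
3. Run the selected jobs on K further machines. The other tight jobs whose windows contain t wait.

A tight job that finishes early continues to take part until its deadline. When it is selected, its machine idles. The selection changes only at a release, at a deadline, or when a vessel fills. It is therefore constant on each of finitely many half-open intervals.

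**Theorem 3.1 (Bounded Load Suffices).** *If L(J) ≤ κ, then Algorithm 1 meets every deadline of J using at most 4000κ machines.*

## 4. The Feasibility Test

We now turn to estimating L*(𝒯). Proofs are given in Appendix A.3.

### 4.1. A Critical Arrival Pattern

We first show why it is not enough to examine intervals.

**Example 4.1 (Intervals Do Not Reveal the Load).** Let Π_i = (2n^{n+1})^i for i ≥ 0. For i = 1, …, n, give task i period Π_i, deadline D_i = Π_i/n and laxity Π_{i−1}.

Consider any legal job set and any interval of length t. A task with Π_{i−1} ≥ t forces no work into the interval. A task with Π_i ≤ t forces at most (t/Π_i + 2)D_i ≤ 3t/n. At most one task remains, so the total forced work is at most 4t.Now release each task i at all multiples of Π_i in [0, Π_n). Let T be the set of times that lie in a window of every task. A window of task i that meets T does so in length D_i·n^{−(i−1)}, which is at least twice its laxity. Thus every task forces at least |T|/2 work into T, and L*(𝒯) ≥ n/2.

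We handle sets such as this one by comparing every legal job set with a single rounded one.

**Definition 4.2 (Critical Job Set).** For each tight task i, let x_i = ⌊log₂ D_i⌋ and y_i = ⌈log₂ Π_i⌉. Let Y be the largest y_i. The *critical job set* Ĵ has a job for each tight task i and each multiple r of 2^{y_i} in [0, 2^Y). This job has window [r, r + 2^{x_i}) and laxity ℓ_i/4.

**Theorem 4.3 (The Critical Job Set is Nearly Worst).** *If all tasks are tight, then*

$$L(\hat J)/70\;\le\; L^*(\mathcal T)\;\le\; 9L(\hat J).$$

### 4.2. Computing the Load

Any two windows of Ĵ are nested or disjoint. As in [10], we can therefore pour the jobs one at a time, most restricted first, and never revise a choice.

**Algorithm 2 (Pouring).** Divide each time unit into q slots, where q is a common denominator of the job sizes. All slots start at level 0. Process the jobs of Ĵ in nondecreasing order of window length. A job of size p takes qp slots of lowest level in its window, and raises each of them by one. Return the final maximum level M.

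**Theorem 4.4 (Pouring is Exact and Fast).** *M = ⌈L(Ĵ)⌉. Furthermore, M can be computed in time polynomial in the encoding length of 𝒯.*

Loose tasks need only a standard demand estimate, of the kind used in [3]. With i and k ranging over the loose tasks, let

$$\Lambda=\sum_i \frac{p_i}{\Pi_i}+\max_k\frac1{D_k}\sum_{i:\,D_i\le D_k}p_i .$$

We set Λ = 0 if there are no loose tasks, and M = 0 if there are no tight tasks.

**Theorem 4.5 (Estimating the Worst Load).** *The number Q = M + Λ is computable in polynomial time, and satisfies L\*(𝒯) ≤ 9Q and Q ≤ 72L\*(𝒯) + 1.*

**Corollary 4.6 (Feasibility Test — Identical Machines).** *Let m be a positive integer.*
1. *If Q > 73m, then some legal job set is infeasible on m machines.*
2. *If Q ≤ 73m, then Algorithm 1 with κ = 657m meets every deadline of every legal job set.*

In the second case every legal job set is feasible on 657m machines. The test therefore also certifies the algorithm of [15] on O(m log log m) machines, which is the question as posed there. Without a given m, the choice κ = ⌈9Q⌉ yields the approximation in Theorem 1.2(3).

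## 5. Heterogeneous Machines

We now allow arbitrary speeds s_1 ≥ … ≥ s_m. We replace the platform by groups of identical virtual machines, and split each job among the groups. The split depends only on the job's size and window length, so it applies to tasks as well. Proofs are given in Appendix A.4.

**Definition 5.1 (Bands).** Let Φ(u) = Σ_i (s_i − u)⁺ for u ≥ 0. For c = 0, 1, 2, …, let u_c satisfy Φ(u_c) = 2^{−c}Φ(0). For u ∈ [u_c, u_{c+1}), let k(u) be

$$\frac{\Phi(u_c)-\Phi(u_{c+1})}{u_{c+1}-u_c}$$

rounded up to a power of 4.

The function Φ is convex, with slopes in [−m, −1] on [0, s_1). Hence k is nonincreasing and takes finitely many values. Its level sets are the *bands* [z_b, z_{b−1}), where s_1 = z_0 > z_1 > … > z_B = 0. Band b has *width* w_b = z_{b−1} − z_b, and we write k_b for the value of k on it.

We regard band b as a group of k_b virtual machines of speed w_b. Unlike real machines, different bands may serve one job simultaneously.

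**Lemma 5.2 (Bands Can Be Simulated).** *Let C be a positive integer. Suppose that an online schedule uses at most Ck_b virtual machines in each band b, and never gives a job two machines of the same band at once. Then it can be carried out online on 8C copies of each real machine.*

Write v_j = p_j/|I_j|. We assume v_j ≤ s_1, since otherwise j alone is infeasible.

**Definition 5.3 (Splitting a Job).** The *class* of job j is the least a ∈ {1, …, B} such that v_j > z_a + w_a/4. If there is none, its class is a = B+1. Let

$$\varepsilon_a=\frac{\Phi(z_{a-1})}{2k_a}\ \ (a\le B),\qquad \varepsilon_{B+1}=0,\qquad \sigma_j=(z_{a-1}-v_j)^++\varepsilon_a .$$

The job is split into the following pieces, all with window I_j. The size of a piece is its running time on a virtual machine of its band.

- If a ≥ 2, there is an *upper piece* in band a−1, of size ((v_j − z_{a−1})⁺ + ε_a)·|I_j| / w_{a−1}.
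- In each band b ≥ a, there is a *lower piece* with laxity |I_j|·min{1/2, 2^{a−b−1}σ_j/w_b}.

We write J^b for the set of pieces in band b.

The pieces together supply at least ((v_j − z_{a−1})⁺ + ε_a + z_{a−1} − σ_j)·|I_j| = p_j units of work. The term ε_a gives every job of class a a small equal share of the faster bands, which the job converts into laxity. An offline schedule may share these bands very unequally. The next theorem shows that it gains only a constant factor by doing so.

**Theorem 5.4 (Splitting Preserves Load).** *If J is feasible on the platform, then L(J^b) ≤ 5500k_b for every band b.*

Running Algorithm 1 in each band, and testing each band by Corollary 4.6, gives the two parts of Theorem 1.3.

**Theorem 5.5 (Online Scheduling — Heterogeneous Machines).** *There is an absolute constant C and a deterministic online algorithm that, given C copies of each machine of any platform, meets every deadline of every job set that is feasible on that platform.*

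**Theorem 5.6 (Feasibility Test — Heterogeneous Machines).** *There is an absolute constant C and a deterministic polynomial-time algorithm that, given a task system and a platform, correctly asserts one of the following.*
1. *Some legal job set is infeasible on the platform.*
2. *An explicit online scheduler meets every deadline of every legal job set on C copies of each machine.*

**Remark 5.7 (Deadlines beyond the Period).** Theorem 5.6 extends to tasks with D_i > Π_i, under the usual rule that the jobs of a task run one after another. For these tasks, averaging a schedule of a long periodic pattern shows that

$$\sum_i (p_i/\Pi_i-u)^+\le\Phi(u)\quad\text{for all }u\ge0$$

is necessary. By convexity, it suffices to check this at u = 0, s_1, …, s_m. If it holds, then by Lemma A.7 one further copy of the platform can give each such task p_i/Π_i work in every time unit. Each of its jobs then finishes within one period.

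## 6. Discussion

Up to a constant factor, additional machines make up both for not knowing the future and for having only polynomial time to analyse a task system. This remains true when the machines have different speeds.

Our constants are far too large for practical use, and we have not tried to optimize them. Their best values remain open. Our schedules also use migration, so they do not settle the approximability of the partitioned problem of [6].

# APPENDIX

## A. Proofs and Auxiliary Results

### A.1. Analysis of L

We begin with three quantities related to the load. With I ranging over intervals, the *density* and the *crowding* of J are

$$\operatorname{dens}(J)=\sup_I\frac1{|I|}\sum_{I_j\subseteq I}p_j,\qquad \operatorname{cr}(J)=\sup_I\frac1{|I|}\sum_{I_j\subseteq I}|I_j| .$$

For vectors θ, θ′ of nonnegative thresholds, one per job, let

$$N(J;\theta,\theta')=\sup_T\frac1{|T|}\sum_{j:\ \theta_j<|T\cap I_j|\le\theta'_j}|T\cap I_j|,\qquad N(J;\theta)=N(J;\theta,\infty).$$

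Both cr and N ignore job sizes. Throughout, h_j = |I_j|/2.

By the definitions, N is subadditive in J and nonincreasing in θ, and

$$\operatorname{dens}(J)\le L(J)\le N(J;\ell),\qquad N(J;2\ell)\le2L(J),$$

$$N(J;\min\{\theta,\theta'\})\le N(J;\theta)+N(J;\theta').$$

**Lemma A.1 (Spilling).** *For every time set T and λ ≥ 1 there is a time set T^λ with |T^λ| ≤ 2λ|T| such that, for every interval I,*

$$|T^\lambda\cap I|\ge\min\{|I|,\ \lambda|T\cap I|\}.$$

*Proof.* Pour liquid of height λ onto T, let the time axis hold liquid up to height 1, and let the excess flow only to the right. Formally, feed a queue at rate λ during T, serve it at rate 1, and let T^→ be the set of times at which the server is busy. Then |T^→| = λ|T|. Define T^← in the same way with time reversed, and let T^λ = T^→ ∪ T^←, written with half-open intervals.

Suppose that I = [a, b) is not contained in T^λ. Then both queues are empty at some t ∈ I. All liquid poured onto [a, t) and flowing right has settled within [a, t), so |T^→ ∩ [a, t)| ≥ λ|T ∩ [a, t)|. Symmetrically, |T^← ∩ [t, b)| ≥ λ|T ∩ [t, b)|. Adding these proves the claim. ∎

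**Lemma A.2 (Changing Thresholds).** *Let r ≥ 0 be an integer.*
1. *N(J; h) ≤ 4 cr(J).*
2. *If all jobs are loose, then L(J) ≤ 4 dens(J).*
3. *If θ ≤ h and α > 0, then N(J; αθ, 2^r αθ) ≤ 2r·N(J; θ). In particular, N(J; 2^{−r}θ) ≤ (1+2r)·N(J; θ).*
4. *If all jobs are tight, then N(J; 2^{−r}ℓ) ≤ (30+20r)·L(J).*

*Proof.* Fix T. If |T ∩ I_j| > h_j, then I_j lies within one component interval of T². Since |T²| ≤ 4|T|, summing over these components shows that such jobs have total window length at most 4 cr(J)|T|, and total size at most 4 dens(J)|T|. The first bound gives Part 1. The second gives Part 2, because a loose job forces work into T only if |T ∩ I_j| > h_j, and never forces more than p_j.

For Part 3 it suffices to treat r = 1 and add up r consecutive ranges. If α ≥ 1 the claim is immediate. Otherwise let λ = 1/α. A job with αθ_j < |T ∩ I_j| ≤ 2αθ_j satisfies θ_j < λ|T ∩ I_j| ≤ |I_j|. Hence |T^λ ∩ I_j| ≥ λ|T ∩ I_j| > θ_j. Summing over these jobs,

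$$\lambda\sum_j|T\cap I_j|\le N(J;\theta)\,|T^\lambda|\le2\lambda N(J;\theta)\,|T| .$$

For Part 4, tightness gives cr(J) ≤ 2L(J). Let θ = min{2ℓ, h}. By Part 1, N(J; θ) ≤ 2L(J) + 8L(J). Since 2^{−r−1}θ ≤ 2^{−r}ℓ, Part 3 gives N(J; 2^{−r}ℓ) ≤ (3+2r)·10L(J). ∎

### A.2. Proofs and Auxiliary Results for Section 3

We say that a job *covers* the times in its window.

**Lemma A.3 (Thinning).** *For every job set G and integer y ≥ 1, there is F ⊆ G such that:*
1. *Every time is covered by at most 2y jobs of F.*
2. *For every time, either F has at least y jobs covering it, or F contains all jobs of G covering it.*

*Proof.* Take an inclusion-minimal F satisfying Part 2. Suppose that more than 2y of its jobs cover one time. Among these, mark y with the smallest release times and y with the largest deadlines. Every time covered by an unmarked one is covered by y marked ones. An unmarked job can thus be removed, a contradiction. ∎

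**Lemma A.4 (Many Selected Jobs Imply High Load).** *Let J be the set of tight jobs. If Algorithm 1 ever selects K jobs at once, then N(J; 2^{−8}ℓ) > K/20.*

*Proof.* Let j_1(t), j_2(t), … be the jobs selected at time t, from latest to earliest. We use two properties of the vessels.

- (V1) At time t, vessels 0, …, i−1 of job j_i(t) are full.
- (V2) Whenever liquid is settling in vessel c of job j, at least c jobs later than j are selected.

*Blocks.* Let T be a time set throughout which at least k jobs are selected. Call x ∈ {1, 2, 4, …} *admissible* if 3x − 2 ≤ k. For admissible x, define

$$B_x=\{k-2x+2,\dots,k-x+1\},\qquad G_x=\{j_i(t): t\in T,\ i\in B_x\}.$$

The blocks B_1, B_2, B_4, … are consecutive and descending, and |B_x| = x.

For j ∈ G_x, let E_{x,j} be the set of times at which liquid settles in its x vessels k−3x+2, …, k−2x+1. Suppose j = j_i(t) with t ∈ T and i ∈ B_x. By (V1), these vessels are full at time t, so

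$$E_{x,j}\subseteq[r_j,t)\qquad\text{and}\qquad|E_{x,j}|=x\ell_j/K. \tag{1}$$

Let E_x be the union of E_{x,j} over j ∈ G_x. By (V2), at least k−3x+2 jobs are selected throughout E_x.

*Stages.* Let T_0 be an interval throughout which K jobs are selected, and let k_0 = K. At stage g, apply the definitions above to (T_g, k_g).

- If some admissible x has |E_x| ≥ 2|T_g|, take the least such x. Set T_{g+1} = E_x, k_{g+1} = k_g − 3x + 2 and y_g = ⌈x/2⌉, and continue.
- Otherwise, stop. If k_g > 0, let y_g be the largest admissible x. If k_g = 0, let y_g = 0.

In both cases record G^g = G_{y_g} and E^g = E_{y_g}, taking both to be empty if y_g = 0.

Since k_g strictly decreases, the process stops, say at stage H. For g < H we have k_g − k_{g+1} ≤ 6y_g. Also k_H ≤ 6y_H, because either k_H = 0 or 2y_H is not admissible.

For g < H, the minimality of x gives |E^g| ≤ |T_{g+1}|. The stopping rule gives |E^H| ≤ 2|T_H|. As the lengths |T_g| at least double at each stage,

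$$\sum_g y_g\ge K/6\qquad\text{and}\qquad\sum_g|E^g|\le4|T_H|. \tag{2}$$

*Covering.* We claim that for every g ≤ H and t ∈ T_g there are pairwise disjoint sets Y_f(t) ⊆ G^f, for f < g, with the following properties. First, |Y_f(t)| = y_f. Second, all their jobs cover t and are earlier than each of j_1(t), …, j_{k_g}(t).

The claim is vacuous for g = 0. Assume it for some g < H, let x be the value chosen at stage g, and let t′ ∈ T_{g+1}. Then t′ ∈ E_{x,j} for some j = j_i(t) with t ∈ T_g and i ∈ B_x. Set

$$Y_f(t')=Y_f(t)\ \ (f<g),\qquad Y_g(t')=\{j_{i'}(t):i'\in B_{y_g}\}.$$

By the induction hypothesis these sets are disjoint. Every i′ ∈ B_{y_g} satisfies i′ ≥ i, so each job in these sets is j or is earlier than j. Each of them covers t, and hence covers t′ ∈ [r_j, t). By (V2), the first k_{g+1} jobs selected at t′ are later than j. This proves the claim.

For t ∈ T_H, we add the set Y_H(t) = {j_i(t) : i ∈ B_{y_H}}, which is empty if y_H = 0. It is disjoint from the other sets Y_f(t).

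*Thinning.* For g = 0, …, H in turn, apply Lemma A.3 with y = y_g to G^g ∖ (F_0 ∪ … ∪ F_{g−1}), and call the result F_g. If y_g = 0, let F_g be empty. Let F be the union of the F_g.

By (1), each j ∈ F_g covers a part of E^g of length y_gℓ_j/K. No time is covered by more than 2y_g jobs of F_g. Hence Σ_{j∈F_g} ℓ_j ≤ 2K|E^g|, and (2) gives

$$\sum_{j\in F}\ell_j\le8K|T_H|. \tag{3}$$

Fix t ∈ T_H, and let c be the number of jobs of F that cover t. For each g, either F_g has at least y_g jobs covering t, or Y_g(t) ⊆ F. The sum of y_g over stages of the first kind is at most c, because the sets F_g are disjoint. The sum over stages of the second kind is also at most c, because the sets Y_g(t) are disjoint. By (2), c ≥ K/12.

Therefore Σ_{j∈F} |T_H ∩ I_j| ≥ K|T_H|/12. By (3), the jobs with |T_H ∩ I_j| ≤ 2^{−8}ℓ_j account for at most K|T_H|/32 of this sum. Since 1/12 − 1/32 > 1/20, the lemma follows. ∎

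*Proof of Theorem 3.1.* By Lemma A.2(4), the tight jobs satisfy N(J; 2^{−8}ℓ) ≤ 190κ = K/20. By Lemma A.4, the count c never reaches K. A tight job therefore waits only while its total waiting time is below (c+1)ℓ_j/K ≤ ℓ_j, and so it meets its deadline.

Suppose that a loose job j misses its deadline. Then for more than half of I_j, all 6κ machines run jobs whose windows meet I_j and are no longer than I_j. These jobs have total size more than 3κ|I_j|, and their windows lie in an interval of length 3|I_j|. This contradicts dens(J) ≤ κ.

The algorithm uses 3806κ machines in total. ∎

### A.3. Proofs and Auxiliary Results for Section 4

A *dyadic interval* is an interval [a2^s, (a+1)2^s) with integers a, s ≥ 0. By *digit s* of a time t we mean the coefficient of 2^s in the binary expansion of ⌊t⌋.

For a tight task i, call the dyadic intervals of length 2^{y_i} its *cells*, and those of length 2^{x_i} its *positions*. Note that x_i ≤ y_i. Let

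$$V_i(T)=\sum_{\text{cells }C}\ \max_{\text{positions }I\subseteq C}\bigl(|T\cap I|-\ell_i/4\bigr)^+ .$$

The critical job set uses the leftmost position of every cell. The next lemma shows that no other choice of positions gives a higher load.

**Lemma A.5 (Compression).** *For every time set T ⊆ [0, ∞), we have Σ_i V_i(T) ≤ L(Ĵ)·|T|.*

*Proof.* Both sides are additive over dyadic intervals of length 2^Y, and invariant under shifts by 2^Y. We may thus assume T ⊆ [0, 2^Y).

Let T_0 = T. For s = 0, …, Y−1, obtain T_{s+1} from T_s as follows. Pair each time t whose digit s is 0 with t + 2^s. If exactly one time of a pair belongs to T_s, replace it by the smaller time of the pair. This preserves length.

Define V_i^s like V_i, but allow only positions whose digits e vanish for all x_i ≤ e < min{s, y_i}. Then V_i^0 = V_i, while V_i^Y allows only leftmost positions. We show that V_i^{s+1}(T_{s+1}) ≥ V_i^s(T_s).

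- If s < x_i, then every pair lies within one position. Neither the intersection lengths nor the allowed positions change.
- If x_i ≤ s < y_i, take a maximizing position I in some cell, and set its digit s to 0. The resulting position I′ lies in the same cell and is allowed in V_i^{s+1}. Moreover, |T_{s+1} ∩ I′| ≥ |T_s ∩ I|.
- If s ≥ y_i, then only leftmost positions are allowed, and these are paired with each other. The intersection lengths (a, b) of a pair become (a′, b′), where a′ + b′ = a + b and a′ ≥ max{a, b}. By convexity of u ↦ (u − ℓ_i/4)⁺, their total contribution does not decrease.

Hence Σ_i V_i(T) ≤ Σ_i V_i^Y(T_Y) ≤ L(Ĵ)|T_Y| = L(Ĵ)|T|. ∎

*Proof of Theorem 4.3.* Let J be legal, and fix a time set T. A window I_j of task i meets at most three positions, since D_i < 2^{x_i+1}. Summing over these positions I,

$$(|T\cap I_j|-\ell_i)^+\le\sum_I(|T\cap I|-\ell_i/4)^+ .$$

A cell meets at most three windows of task i, since 2^{y_i} + D_i < 3Π_i. Summing over the jobs of task i thus produces at most nine terms per cell, with total at most 9V_i(T). By Lemma A.5, L(J) ≤ 9L(Ĵ).

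Conversely, let J consist of jobs of the original tasks, released at the same times as the jobs of Ĵ. It is legal because 2^{y_i} ≥ Π_i. Each window of Ĵ is contained in the corresponding window of J. By Lemma A.2(4),

$$L(\hat J)\le N(J;\ell/4)\le70L(J). \qquad ∎$$

For the analysis of Algorithm 2, draw an arc from slot u to slot u′ if some job poured so far has both slots in its window, and takes u but not u′. The next lemma is the discrete counterpart of the liquid being at rest.

**Lemma A.6 (Equilibrium).** *After each step of Algorithm 2, if there is a directed path from u to u′, then the level of u exceeds the level of u′ by at most one.*

*Proof.* We use induction on the steps. Let j be the new job, and let f and f′ be the levels before and after pouring it. Every previously processed window is contained in I_j or disjoint from it. Hence no arc joins a slot inside I_j to a slot outside it. Paths outside I_j are unaffected, so consider a path inside I_j.

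Suppose first that it uses only old arcs. The difference in levels increases only if j takes u but not u′. In that case f(u) ≤ f(u′), so the new difference is at most one.

Otherwise, let a be the tail of the first new arc on the path, and let a′ be the head of the last one. The job j takes a but not a′. By induction, f(u) ≤ f(a) + 1 and f(a′) ≤ f(u′) + 1.

Let θ be the largest old level of a slot taken by j. Every slot of I_j not taken by j has old level at least θ.

- If j takes u, then f′(u) ≤ θ + 1. If not, then f′(u) = f(u) ≤ f(a) + 1 ≤ θ + 1.
- If j takes u′, then f′(u′) = f(u′) + 1 ≥ f(a′) ≥ θ. If not, then f′(u′) = f(u′) ≥ θ.

Hence f′(u) ≤ f′(u′) + 1. ∎

*Proof of Theorem 4.4.* Algorithm 2 produces a schedule on M machines, so L(Ĵ) ≤ M.

Take a slot of level M, and let T be the union of this slot and all slots reachable from it. By Lemma A.6, all of these have level at least M−1. The work scheduled in T is therefore more than (M−1)|T|. If job j takes a slot in T, then T contains every slot of I_j that j does not take. The work of j in T is then exactly |T ∩ I_j| − ℓ_j. Thus L(Ĵ) > M−1, and M = ⌈L(Ĵ)⌉.

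For the running time, assign to each dyadic interval in [0, 2^Y) a *type* (s, r). Here 2^s is its length, and r ≤ Y is the largest integer such that 2^r divides its left endpoint. An interval of type (s, r) is a window of task i exactly when x_i = s and y_i ≤ r. If s > 0, its two halves have types (s−1, r) and (s−1, s−1).

After pouring all jobs whose windows lie within a given dyadic interval, record how many of its slots have each level 0, …, n. We compute this histogram as follows. If s = 0, start from q slots of level 0. Otherwise, start from the sum of the histograms of the two halves. Then pour the jobs whose window is the interval itself.

Each pouring step raises a prescribed number of lowest slots. It takes O(n) arithmetic operations on the histogram, and its effect on the histogram does not depend on tie-breaking. By induction, the histogram depends only on the type.

There are O((Y+1)²) types, and all entries are at most q2^Y. The computation therefore takes polynomial time. The value M is the highest occupied level for type (Y, Y). ∎

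*Proof of Theorem 4.5.* An interval of length t contains no window of task i if D_i > t, and at most 1 + t/Π_i windows otherwise. The loose jobs of a legal job set therefore have density at most Λ. By Lemma A.2(2), their load is at most 4Λ. With Theorems 4.3 and 4.4, this gives L*(𝒯) ≤ 9M + 4Λ ≤ 9Q.

Releasing all tasks periodically for a long time shows that the first term of Λ is at most L*(𝒯). Releasing one job of each task at time 0 shows the same for the second term. Finally, M ≤ 70L*(𝒯) + 1 by Theorems 4.3 and 4.4. ∎

*Proof of Corollary 4.6.* If Q > 73m, then L*(𝒯) > (73m−1)/72 ≥ m, so some legal job set has load greater than m. Otherwise L*(𝒯) ≤ 657m, and Theorem 3.1 applies. ∎

### A.4. Proofs and Auxiliary Results for Section 5

We use the following classical theorem [11, 14]. Given amounts of work can be completed within one time unit on a platform if and only if both of the following hold:

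- Their total is at most s_1 + … + s_m.
- For each k < m, the k largest amounts total at most s_1 + … + s_k.

When these conditions hold, a schedule can be found in polynomial time.

**Lemma A.7 (Realizing Rates).** *Amounts ρ_j ≥ 0 can be completed within one time unit if Σ_j (ρ_j − u)⁺ ≤ Φ(u) for all u ≥ 0.*

*Proof.* Taking u = 0 bounds the total. Taking u = s_k shows that any k amounts total at most ks_k + Φ(s_k) = s_1 + … + s_k. ∎

**Lemma A.8 (Properties of the Bands).** *The bands are computable in polynomial time, and satisfy:*
1. *k_b ≥ 4k_{b−1} for b ≥ 2.*
2. *∫_u^{s_1} k(u′) du′ ≤ 8Φ(u) for 0 ≤ u ≤ s_1.*
3. *2Φ(z_{b−1}) ≤ Φ(z_b) ≤ 2k_b w_b for every b.*

*Proof.* Part 1 holds by definition.

Let Φ̃ interpolate Φ linearly between the points u_c, with Φ̃(s_1) = 0. Since Φ halves between consecutive points, Φ̃ ≤ 2Φ. Also, k lies between |Φ̃′| and 4|Φ̃′|. This gives Part 2.

Each z_b with b ≥ 1 is one of the points u_c, and Φ(z_0) = 0. Hence Φ(z_{b−1}) ≤ Φ(z_b)/2. It follows that Φ(z_b)/2 ≤ Φ(z_b) − Φ(z_{b−1}) ≤ k_b w_b, which gives Part 3.

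Finally, k is constant from the first u_c that lies on the last linear piece of Φ before s_1. The index of this point is polynomially bounded in the input length. Each u_c is found by solving a linear equation. ∎

*Proof of Lemma 5.2.* Fix a time. Let χ_j(u) = 1 if job j is running in the band containing u, and χ_j(u) = 0 otherwise. The job receives work at rate ρ_j = ∫_0^{s_1} χ_j. For 0 ≤ u ≤ s_1,

$$\sum_j(\rho_j-u)^+\le\sum_j\int_u^{s_1}\chi_j\le C\int_u^{s_1}k\le8C\,\Phi(u).$$

For u > s_1 the left side vanishes. By convexity, the same bound holds for the average rates over any interval [t, t+1) with t an integer. These averages are known at time t, because releases occur only at integer times. The function 8CΦ belongs to the platform with 8C copies of each machine, so Lemma A.7 realizes the averages on that platform. As deadlines are integers, they are still met. ∎

*Proof of Theorem 5.4.* Fix a feasible schedule of J on the platform. Let ρ_j(t) be the speed of the machine running j at time t, or 0 if there is none. At all times, Σ_j (ρ_j(t) − u)⁺ ≤ Φ(u). By convexity, for every interval I and every u ≥ 0,

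$$\sum_{I_j\subseteq I}(v_j-u)^+|I_j|\;\le\;\sum_{I_j\subseteq I}\int_{I_j}(\rho_j(t)-u)^+\,dt\;\le\;\Phi(u)|I|. \tag{4}$$

Let J_a be the set of jobs of class a. For a ≤ B, applying (4) with u = z_a and then Lemma A.8(3) gives

$$\operatorname{cr}(J_a)\le\frac{\Phi(z_a)}{w_a/4}\le8k_a,\qquad\text{and hence}\qquad N(J_a;h)\le32k_a. \tag{5}$$

*Upper pieces.* The upper pieces in band b come from class a = b+1. By Lemma A.8, ε_a ≤ w_b/4. By the definition of the classes, v_j − z_b ≤ w_b/4. These pieces are therefore loose. By (4) and (5), their density is at most (Φ(z_b) + 4Φ(z_b))/w_b ≤ 10k_b. By Lemma A.2(2), their load is at most 40k_b.

*Time spent on slow machines.* Let τ_{jb} be the length of time within I_j during which ρ_j(t) ≤ z_b + w_b/2, and let τ_b = (τ_{jb})_j. At most Φ(z_b)/(w_b/2) ≤ 4k_b machines are faster than z_b + w_b/2. A job with |T ∩ I_j| > 2τ_{jb} uses these machines for more than half of T ∩ I_j. Hence

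$$N(J;2\tau_b)\le8k_b. \tag{6}$$

For j ∈ J_a with a ≤ B, let

$$e_j=\frac1{|I_j|}\int_{I_j}(\rho_j(t)-z_{a-1})^+\,dt .$$

Let b ≥ a. Since z_{a−1} ≥ z_b + w_b, we have p_j ≤ (z_{a−1} + e_j)|I_j| − τ_{jb}w_b/2. Together with z_{a−1} − v_j ≤ σ_j, this gives

$$2\tau_{jb}\le 8\max\{\sigma_j,e_j\}\,|I_j|/w_b. \tag{7}$$

*Lower pieces.* Fix b. The lower piece of a job j ∈ J_a, with a ≤ b, has laxity min{h_j, γ_j}, where γ_j = 2^{a−b−1}σ_j|I_j|/w_b. By (5) and (6), the load of the lower pieces in band b is at most

$$8k_b+\sum_{a\le b}\bigl(32k_a+N(J_a;\gamma,2\tau_b)\bigr). \tag{8}$$

Fix a ≤ b and write d = b − a. We bound the last term separately for two kinds of jobs.

*Jobs with e_j ≤ σ_j.* Call this set J_{a,0}, and let η_j = σ_j|I_j|/(4w_a). By Lemma A.8(3), ε_a ≤ w_a/2. Thus σ_j ≤ 2w_a and η ≤ h.

Applying (7) in band a gives 2τ_{ja} ≤ 32η_j. By (5) and (6),

$$N(J_{a,0};\min\{32\eta,h\})\le 40k_a .$$

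Lemma A.2(3) with r = 5 now gives N(J_{a,0}; η) ≤ 440k_a.

On J_{a,0}, the vector γ is a fixed positive multiple of η, and (7) gives 2τ_{jb} ≤ 2^{d+4}γ_j. A second application of Lemma A.2(3) yields

$$N(J_{a,0};\gamma,2\tau_b)\le880(d+4)k_a .$$

*Jobs with e_j > σ_j.* Such jobs exist only if a ≥ 2, and they satisfy e_j > ε_a > 0. For g ≥ 1, let J_{a,g} consist of those with 2^{g−1}ε_a < e_j ≤ 2^g ε_a. By (4) with u = z_{a−1},

$$\operatorname{cr}(J_{a,g})\le\frac{\Phi(z_{a-1})}{2^{g-1}\varepsilon_a}=2^{2-g}k_a .$$

Let α = 2^{−d}ε_a/w_b. On J_{a,g} we have γ_j ≥ αh_j, and (7) gives 2τ_{jb} ≤ 2^{g+d+4}αh_j. By Lemma A.2(1) and (3),

$$N(J_{a,g};\gamma,2\tau_b)\le32\cdot2^{-g}(g+d+4)k_a .$$

The sum of these bounds over g ≥ 1 is 32(d+6)k_a.

*Conclusion.* Substitute both bounds into (8), use k_a ≤ 4^{−d}k_b, and add the upper pieces:

$$L(J^b)\le48k_b+\sum_{d\ge0}4^{-d}(3744+912d)\,k_b\le5500k_b. \qquad ∎$$

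*Proof of Theorem 5.5.* Split each job on arrival. In band b, run Algorithm 1 with κ = 5500k_b. By Theorems 5.4 and 3.1, every piece is completed within its window, so every job receives at least its size. Lemma 5.2 carries out this schedule on 8·4000·5500 copies of each machine. ∎

*Proof of Theorem 5.6.* If p_i > s_1D_i for some task, assert Part 1. Otherwise, split every task according to Definition 5.3. A task has at most one piece in each band, and that piece inherits its deadline and period. This gives a task system 𝒯^b for each band b, in polynomial time. Apply Corollary 4.6 to 𝒯^b with 5500k_b machines.

Suppose that Q > 73·5500k_b for some band b. By Theorem 4.5, some legal job set of 𝒯^b has load greater than 5500k_b. Release the corresponding original tasks at the same times. The resulting job set is legal, and by Theorem 5.4 it is infeasible on the platform. We assert Part 1.

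Otherwise, for every band b, Algorithm 1 with κ = 657·5500k_b completes all pieces of every legal job set. By Lemma 5.2, Part 2 holds with C = 8·4000·657·5500. ∎
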